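# Local law and GOE level spacings for the Anderson Hamiltonian on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Schrödinger operator $-\Delta+\sigma\xi$ on the round two-dimensional sphere, where $\xi$ is white noise and $\sigma>0$ is fixed. We prove that, for almost every realization of the potential, the unfolded spacings of its eigenvalues are distributed as those of the Gaussian orthogonal ensemble (GOE). The operator is fixed, and the only limit taken is that of high energy. We also prove a local semicircle law inside each spectral cluster, which makes the unfolding explicit. Both results extend to a class of non-Gaussian noises.

## 1 Introduction

A central prediction of quantum chaos is that the high energy levels of a chaotic or disordered system with time-reversal symmetry are spaced like the eigenvalues of a large GOE matrix. Bohigas, Giannoni and Schmit [5] formulated it for billiards, and it has extensive numerical support. The prediction concerns a single operator: one lists its first $n$ eigenvalues, forms the histogram of their normalized spacings, and lets $n\to\infty$. To our knowledge, no Laplace or Schrödinger operator on a compact manifold has been proved to behave in this way, even with a random potential. We refer to [20] for an introduction to the problem.

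The known results are of other kinds. Random matrix statistics have been established for many sequences of models of growing size. These include correlated mean-field matrices ([9]), band matrices ([25]), Schrödinger operators on long boxes with vanishing noise ([23]) and, in recent preprints, random regular graphs of fixed degree with weak disorder ([18]). For hyperbolic surfaces, the GOE variance of smooth linear statistics is known after averaging over surfaces of growing genus ([21]). The closest result for a fixed operator concerns the stochastic Airy operator on the half-line ([19]). It is the edge limit of the $\beta$-ensembles, and it has GOE statistics for one value of the coupling constant.

In this paper, we solve the problem for the Anderson Hamiltonian $-\Delta+\sigma\xi$ on $S^2$. This operator was constructed on the torus in [2] and on compact surfaces in [17]. On the sphere, the eigenvalue $\ell(\ell+1)$ of the Laplacian splits into a cluster of $N=2\ell+1$ eigenvalues. For a smooth potential, the cluster is governed by the averages of the potential over great circles ([24]). White noise behaves differently. Our main contributions are

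1. a local semicircle law for the clusters, in integrated form, down to the scale $N^{-1+\epsilon}$ (Theorem 2.4), and
2. almost sure convergence of the spacing statistics to those of the GOE, for every $\sigma>0$, both cluster by cluster and for the whole spectrum (Theorem 2.5).

To handle non-Gaussian noise, we use tools from the treatment of sparse block models by Hwang, Lee and Yang [12], which builds on [13, 15]. They split the leading term of a cumulant expansion into a scalar part and a part that depends on the block structure. This leads to a scalar self-consistent equation, and they then use recursive moment estimates and a flow to a Gaussian model. We view the operator as a block matrix whose blocks are the eigenspaces of $\Delta$. The addition theorem for spherical harmonics plays the role of their normalization of the variances, and Sogge's $L^4$ estimate supplies a sparsity parameter $q\sim N^{1/4}$. This gives a weak local law. A related use of cumulant expansions for sums of independent matrices is in [6].

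Further arguments are needed at the scale of one spacing, because the coupling between different blocks can move an eigenvalue by about $\sqrt N$ spacings. We show that, with this coupling included, a cluster still agrees to within a small fraction of a spacing with the spectrum of a matrix that has an independent GOE component. We then prove, by a convexity argument, that the empirical spacing statistics of such a matrix are close to those of the GOE with very high probability. This last bound is what allows us to fix the realization of the potential.

Section 2 contains the definitions and main results, and Section 3 outlines the proof. We prove the weak local law in Section 4 and find the GOE component in Section 5. Sections 6 and 7 prove the two theorems. Properties of the free convolution and the construction of the operator are given in Appendices A and B.

**Remark 1.1 (Notational remark).** The letters $c,C$ stand for positive constants independent of $N$. We write $\lambda_1(A)\le\lambda_2(A)\le\cdots$ for the eigenvalues of $A$, and $\|A\|$, $\|A\|_{HS}$ for its operator and Hilbert–Schmidt norms. A function is identified with the operator of multiplication by it, and a density with its measure. We write $W_1$ for the Wasserstein distance and $\mathrm{TV}$ for the total variation of a function.

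## 2 Definition and main results

### 2.1 Model and notations

Let $dx$ be the uniform probability measure on $S^2$. Let $\mathcal H_j$ be the space of real spherical harmonics of degree $j$, on which $-\Delta$ equals $E_j=j(j+1)$. Denote by $P_j$ the projection onto $\mathcal H_j$, and put $\Pi_L=\sum_{j\le L}P_j$. The kernel of $P_j$ is $(2j+1)p_j(x\cdot y)$, where $p_j$ is the Legendre polynomial. In particular, $P_j(x,x)=2j+1$. Fix any real orthonormal basis $(Y_\alpha)$ of spherical harmonics.

**Assumption 2.1.** There is $t_0\in(0,1]$ such that $\omega_\alpha=\zeta_\alpha+\sqrt{t_0}\,g_\alpha$, where all variables on the right are independent. The $g_\alpha$ are standard Gaussian. The $\zeta_\alpha$ are centered and uniformly sub-Gaussian, with variance $1-t_0$.

The series $\xi=\sum\omega_\alpha Y_\alpha$ is white noise when $t_0=1$. Fix $\sigma>0$ and set
$$
\xi_L=\sum_{\deg Y_\alpha\le L}\omega_\alpha Y_\alpha,\qquad
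\kappa_L=\sigma^2\sum_{j\le L}\frac{2j+1}{E_j+1},\qquad
H_L=-\Delta+\sigma\xi_L+\kappa_L .
$$

**Definition 2.2 (High probability and stochastic domination).** An event holds with high probability if, for every $D$, its complement has probability at most $N^{-D}$ for large $N$. We write $X\prec Y$ if $|X|\le N^\epsilon Y$ with high probability for every $\epsilon>0$. In Proposition 2.3 and Appendix B, the large parameter is $L$ instead of $N$.

The following is the usual renormalized construction. We prove it in Appendix B because we need a rate of convergence.

**Proposition 2.3.** Almost surely, as $L\to\infty$ along powers of two, $H_L$ converges in the norm resolvent sense to a self-adjoint operator $H$, which is bounded below and has compact resolvent. Moreover,
$$\max_{n\le L^{1/12}}|\lambda_n(H)-\lambda_n(H_L)|\prec L^{-1/24}.$$

Throughout, $N=2\ell+1$. The rescaled $\ell$-th cluster is
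$$
\mu_a=\frac{\lambda_{\ell^2+a}(H)-E_\ell}{\sigma\sqrt N},\qquad 1\le a\le N .
$$
Let $\nu_\ell$ be its empirical measure and $m_\ell(z)=N^{-1}\sum_a(\mu_a-z)^{-1}$. Let $\rho_{sc}(E)=\frac1{2\pi}\sqrt{(4-E^2)_+}$, with distribution function $F_{sc}$ and Stieltjes transform $m_{sc}$. We unfold the spectrum by a deterministic function:
$$
\mathcal N(E)=\sum_{j\ge0}(2j+1)F_{sc}\Big(\frac{E-E_j}{\sigma\sqrt{2j+1}}\Big),\qquad
s_n=\mathcal N(\lambda_{n+1}(H))-\mathcal N(\lambda_n(H)).
$$

Let $W$ be an $N\times N$ GOE matrix with $\mathbb EW_{ab}^2=(1+\delta_{ab})/N$. For a bounded continuous $O:\mathbb R^r\to\mathbb R$ and an $N\times N$ symmetric matrix $A$, put
$$
\mathcal A_O(A)=\frac1N\sum_{a=1}^{N-r}O(\hat s_a,\dots,\hat s_{a+r-1}),\qquad
\hat s_a=N\big(F_{sc}(\lambda_{a+1}(A))-F_{sc}(\lambda_a(A))\big).
$$
It is classical that $\langle O\rangle=\lim_N\mathbb E\mathcal A_O(W)$ exists ([16]). It is the mean of $O$ under the law of $r$ consecutive gaps of the $\mathrm{Sine}_1$ process. For $r=1$, this law is the Gaudin–Mehta distribution.

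### 2.2 Main results

**Theorem 2.4 (Local semicircle law).** Under Assumption 2.1, we have $\max_a|\mu_a|\prec1$ and, uniformly in $\eta>0$,
$$
\int_{\mathbb R}\big|\operatorname{Im}m_\ell(E+\mathrm i\eta)-\operatorname{Im}m_{sc}(E+\mathrm i\eta)\big|\,dE\prec N^{-1/240}+\frac1{N\eta}.
$$

**Theorem 2.5 (GOE level spacings).** Let $\sigma>0$ and let Assumption 2.1 hold. Almost surely, for every $r\ge1$ and every bounded continuous $O:\mathbb R^r\to\mathbb R$,
$$
\lim_{n\to\infty}\frac1n\sum_{i=1}^nO(s_i,\dots,s_{i+r-1})=\langle O\rangle .
$$
The same limit holds for the average over the single cluster $\ell^2<i\le(\ell+1)^2$ as $\ell\to\infty$.

**Remark 2.6.** The source of chaos here is the rough potential, and the proof uses the multiplicities of the round sphere. The conjecture of [5] for smooth systems with chaotic classical dynamics remains open.

## 3 Strategy and outline of the proof

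### 3.1 Weak local law

Write $P=P_\ell$. The diagonal block of the potential is the matrix $X=N^{-1/2}P\xi_LP$ on $\mathcal H_\ell$, which does not depend on $L\ge2\ell$. Let $G=(X-z)^{-1}$ with $z=E+\mathrm i\eta$. Define the unit vectors $e_x=N^{-1/2}P(\cdot,x)$ and put $d(x)=\langle e_x,Ge_x\rangle$. Then $\int d(x)\,dx=N^{-1}\operatorname{Tr}G$.

**Proposition 3.1.** For every $D\in\mathbb N$, uniformly in $x\in S^2$, $E\in\mathbb R$ and $N^{-1/30}\le\eta\le1$,
$$\mathbb E|d(x)-m_{sc}(z)|^{2D}\le C_D\,(N^{-1/12}\eta^{-2})^{2D}.$$

### 3.2 Gaussian component of a cluster

We reserve a Gaussian part of the noise with variance $t$, and eliminate the other blocks using the remaining noise.

**Proposition 3.2.**

1. We have $\max_a|\mu_a-\lambda_a(X)|\prec N^{-1/2}$ and $\|X\|\prec1$.
2. Let $N^{-2/3}\le t\le t_0$. On an extension of the probability space there are a symmetric matrix $M$ with $\|M\|\prec1$ and an independent GOE matrix $W$ such that
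$$\max_a\big|\mu_a-\lambda_a\big(M+\sqrt{t/64}\,W\big)\big|\prec tN^{-1/2}.$$

The error in the second part is smaller than a spacing when $t\le N^{-1/2-c}$.

### 3.3 Local law and spacing statistics

For deterministic $M$, let $\rho=\rho_{M,\tau}$ be the density of the free convolution of the empirical spectral measure of $M$ with the semicircle law of variance $\tau$. Let $\gamma_a$ be its $a/N$-quantile.

**Lemma 3.3.** Let $\|M\|\le N^{1/100}$ and $0<\tau\le1$.

1. The density $\rho$ is continuous, and $\mathrm{TV}(\rho)\le C(\|M\|+1)/\tau$.
2. Let $R_0=\lceil(\log N)^4\rceil$. With high probability, for all $R_0<a<N-R_0$,
$$\gamma_{a-R_0}-N^{-5}\le\lambda_a(M+\sqrt\tau W)\le\gamma_{a+R_0}+N^{-5}.$$

The second part is due to Huang and Landon [11]; see Appendix A. We obtain Theorem 2.4 by applying this lemma at two values of $t$. Theorem 2.5 then follows from the next result.

**Proposition 3.4.** Let $O$ be bounded and Lipschitz, and let $\delta>0$. Suppose that $M$ is deterministic and
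$$\|M\|\le N^{1/100},\qquad N^{-2/3}\le\tau\le1,\qquad\|\rho_{M,\tau}-\rho_{sc}\|_1\le N^{-1/300}.$$
Then $|\mathcal A_O(M+\sqrt\tau W)-\langle O\rangle|\le\delta$ with high probability, uniformly in $M$ and $\tau$.

For regular initial data, convergence of the law of individual gaps is known from [14]. We need a high probability statement under an $L^1$ hypothesis. As in [4, 10], we condition on the eigenvalues outside a short block. The additional ingredient is the convexity of the logarithm of the Harish-Chandra integral.

## 4 Proof of weak local law

Write $X=\sum_\alpha\omega_\alpha X_\alpha$, where
$$X_\alpha=N^{-1/2}PY_\alpha P=\sqrt N\int Y_\alpha(x)\,e_xe_x^T\,dx .$$
At most $N^2$ terms are nonzero. Parseval's identity gives
$$
\sum_\alpha X_\alpha^2=I,\qquad \frac1N\sum_\alpha\operatorname{Tr}X_\alpha GX_\alpha G=\int d(x)^2dx. \tag{4.1}
$$
Sogge's estimate [22] states that $\|u\|_4\le CN^{1/8}\|u\|_2$ on $\mathcal H_\ell$. Hence, with $q=cN^{1/4}$,
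$$
\sum_\alpha|\langle u,X_\alpha v\rangle|^2=N^{-1}\|uv\|_2^2\le q^{-2}\|u\|_2^2\|v\|_2^2,\qquad \|X_\alpha\|\le q^{-1}.
$$
Put $F=d(x)-m_{sc}$ and $\partial_\alpha=\partial/\partial\omega_\alpha$. Since $\partial_\alpha^kG=(-1)^kk!\,(GX_\alpha)^kG$, we obtain the deterministic bounds
$$
|\partial^k_\alpha F|\le\frac{k!}{q^k\eta^{k+1}},\qquad
\sum_\alpha|\partial_\alpha F|^2\le\frac1{q^2\eta^4},\qquad
\sum_\alpha|\partial_\alpha^kF|\le\frac{k!}{q^{k-2}\eta^{k+1}}. \tag{4.2}
$$
The first holds for $k\ge1$. The last holds for $k\ge2$ and uses $\sum_\alpha\|X_\alpha Ge_x\|^2=\|Ge_x\|^2$. Set $\psi=q^{-1/3}\eta^{-2}$, which is at most $1$ for large $N$.

*Proof of Proposition 3.1.* Suppose first that the $\omega_\alpha$ are Gaussian. By rotation invariance, $\bar m=\mathbb Ed(x)$ does not depend on $x$. Gaussian concentration and (4.2) give $\mathbb E|d(x)-\bar m|^{2D}\le C_D(q\eta^2)^{-2D}$. We apply Stein's lemma and (4.1), and separate the scalar part:
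$$
1+z\bar m=\frac1N\mathbb E\operatorname{Tr}XG=-\bar m^2-\mathbb E\int(d(x)-\bar m)^2dx .
$$
Now $1+z\bar m+\bar m^2=(\bar m-m_{sc})(\bar m+z+m_{sc})$, and the last factor has imaginary part at least $\eta$. Thus $|\bar m-m_{sc}|\le Cq^{-2}\eta^{-5}\le C\psi$, and $\mathbb E|F|^{2D}\le C_D\psi^{2D}$.

In general, evaluate $F$ along the flow $\sqrt s\,\omega+\sqrt{1-s}\,g'$, where $g'$ is an independent standard Gaussian family. The cumulant expansion ([13]; see also [12, Lemma 3.1]) reads
$$
\mathbb E[\omega_\alpha f(\omega_\alpha)]=\sum_{k=2}^{k_0}\frac{\kappa_\alpha^{(k)}}{(k-1)!}\mathbb Ef^{(k-1)}(\omega_\alpha)+O\big(\|f^{(k_0)}\|_\infty\big),
$$
where $\kappa_\alpha^{(k)}$ is the $k$-th cumulant of $\omega_\alpha$. Along the flow, the terms with $k=2$ cancel. By (4.2), the remainders sum to $O(N^2\eta^{-2D}(q\eta)^{-k_0-1})$. For $k_0=k_0(D)$ large, we get
$$
\Big|\frac{d}{ds}\mathbb E|F|^{2D}\Big|\le C\sum_{k=3}^{k_0}\sum_\alpha\mathbb E\big|\partial_\alpha^k|F|^{2D}\big|+\psi^{2D}.
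$$

Consider a term in which the $k\ge3$ derivatives fall on $j\le k$ of the factors $F,\bar F$. If some factor receives at least two derivatives, we sum over $\alpha$ with the last bound in (4.2). Otherwise we use the middle bound. In both cases the differentiated factors contribute at most
$$Cq^{2-k}\eta^{-2k}\le C\psi^k\le C\psi^j .$$
This gives the recursive moment estimate
$$
\Big|\frac{d}{ds}\mathbb E|F|^{2D}\Big|\le C\sum_{j=1}^{2D}\psi^j\,\mathbb E|F|^{2D-j}\le C\big(\mathbb E|F|^{2D}+\psi^{2D}\big).
$$
Gronwall's inequality on $[0,1]$ completes the proof. ∎

## 5 Proof of Proposition 3.2

Let $L$ be the power of two in $[N^{50},2N^{50})$. By Proposition 2.3, replacing $H$ by $H_L$ changes the eigenvalues of the cluster by $O_\prec(N^{-2})$. Note that $\kappa_L=O(\log N)$. Put
$$T=-\Delta-E_\ell,\qquad B=(|T|+N)^{-1/2},\qquad Q=I-P .$$

### 5.1 Products of spherical harmonics

The bijection in the next lemma is classical; see [8] for its use in the perturbation of multiple eigenvalues. We need a quantitative form.

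**Lemma 5.1.** For every real symmetric operator $A$ on $\mathcal H_\ell$, there is $f\in\bigoplus_{i\le\ell}\mathcal H_{2i}$ such that $PfP=A$ and
$$\|f\|_2\le2\|A\|_{HS},\qquad\|BfP\|_{HS}+\|BfB\|_{HS}\le CN^{-1/5}\|A\|_{HS}.$$

*Proof.* By the Funk–Hecke formula,
$$
\|P_jfP\|_{HS}^2=\sum_kw(j,k)\|P_kf\|_2^2,\qquad w(j,k)=\frac{N(2j+1)}2\int_{-1}^1p_jp_\ell p_k .
$$
For even $k$, this vanishes unless $j-\ell$ is even. Let $\beta_n=4^{-n}\binom{2n}n$ for $n\ge0$, and $\beta_n=0$ for $n<0$. Adams' formula [1] gives
$$
w(\ell+2h,2i)=\frac{N(N+4h)}{2(\ell+h+i)+1}\cdot\frac{\beta_{i-h}\,\beta_{i+h}\,\beta_{\ell+h-i}}{\beta_{\ell+h+i}}. \tag{5.1}
$$
The sequence $(\beta_n)_{n\ge0}$ decreases, and $\beta_\ell^2\ge1/(4\ell)$. Thus, for $0\le i\le\ell$,
$$w(\ell,2i)\ge\frac{N^2}{4\ell(4\ell+1)}\ge\frac14 .$$
Hence $\|f\|_2\le2\|PfP\|_{HS}$ on $\bigoplus_{i\le\ell}\mathcal H_{2i}$. This space has dimension $\sum_{i\le\ell}(4i+1)=N(N+1)/2$, so $f\mapsto PfP$ maps it onto the symmetric operators.

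Let $n=N^{2/5}$. Since $\beta_k$ is comparable to $(1+k)^{-1/2}$, (5.1) gives $w(\ell+2h,2i)\le C(1+|h|)^{3/2}w(\ell,2i)$ for $|h|\le n$. We also have $|E_j-E_\ell|=|j-\ell|(j+\ell+1)$ and $\|fP\|_{HS}^2=N\|f\|_2^2$. Therefore
$$
\|BfP\|_{HS}^2\le\frac CN\sum_{|h|\le n}(1+|h|)^{1/2}\|A\|_{HS}^2+\frac C{nN}\|fP\|_{HS}^2\le CN^{-2/5}\|A\|_{HS}^2 .
$$
Finally, $\|BfB\|_{HS}^2\le\operatorname{Tr}f^2B^4=\|f\|_2^2\operatorname{Tr}B^4\le CN^{-1}\|f\|_2^2$. ∎

### 5.2 Elimination of the other blocks

For part 2, write $\xi=\xi'+\sqrt t\,\xi''$, where $\xi''$ is white noise independent of $\xi'$. Put $V=\sigma\xi_L$, $V'=\sigma\xi'_L$ and $U=V-V'$. For part 1, take instead $V'=0$, $U=V$ and $t=1$. In both cases Lemma B.1 gives
$$\|BVB\|+\|BV'B\|\prec N^{-1/2},\qquad\|BUB\|\prec\sqrt{t/N}.$$

For $|e|\le N^{2/3}$, the eigenvalues of $B(T-e)B$ on the range of $Q$ have modulus at least $1/3$. So, with high probability, the operator $D_e=Q(T+V-e)Q$ is invertible on this range, has exactly $\ell^2$ negative eigenvalues, and satisfies $\|B^{-1}D_e^{-1}B^{-1}\|\le4$. The same holds with $V'$ in place of $V$. Define the following maps on $\mathcal H_\ell$, which depend only on $V'$:
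$$
\Gamma=-[Q(T+V')Q]^{-1}QV'P,\qquad J=P+\Gamma,\qquad S=(J^TJ)^{-1/2}.
$$
They satisfy
$$
Q(T+V')J=0,\qquad\|B^{-1}\Gamma\|\prec1,\qquad\|B^{-1}J\|\prec\sqrt N,\qquad\|S-I\|\prec N^{-1}. \tag{5.2}
$$
Set $Z=SJ^T(T+V)JS$. Then $\|Z\|\prec\sqrt N$, because $J^TTJ=\Gamma^TT\Gamma$.

Every function has a unique representation $JSu+v$ with $u\in\mathcal H_\ell$ and $v=Qv$. Complete the square in $v$ in the quadratic form of $T+V-e$. This shows that the number of eigenvalues of $T+V$ below $e$ is $\ell^2$ plus the number of negative eigenvalues of
$$
Z-e-Sr_e^TD_e^{-1}r_eS,\qquad r_e=Q(T+V-e)J=QUJ-e\Gamma .
$$
By (5.2), $\|Br_e\|\prec\sqrt t+|e|/N$. So the last term has norm $O_\prec(t)$, simultaneously for all $|e|\le N^{2/3}$. Taking $e=\lambda_a(Z)\pm N^\epsilon t$, we conclude that
$$
\max_a|\lambda_{\ell^2+a}(H_L)-E_\ell-\kappa_L-\lambda_a(Z)|\prec t. \tag{5.3}
$$
When $V'=0$, we have $Z=\sigma\sqrt NX$. This proves part 1.

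### 5.3 Extraction of the GOE component

Condition on $\xi'$, on the high probability event that $\Gamma$ is defined and $\|B^{-1}\Gamma\|\le N^{1/20}$. Then $Z$ is a fixed matrix plus $\sigma\sqrt t\,\Xi$, where $\Xi=SJ^T\xi''_LJS$ is a centered Gaussian matrix. As for correlated ensembles in [9], it suffices to bound its covariance from below.

Let $A$ be symmetric, put $A'=SAS$, and let $f$ be given by Lemma 5.1 for $A'$. For large $N$,
$$
\|J^TfJ-A'\|_{HS}\le2\|B^{-1}\Gamma\|\|BfP\|_{HS}+\|B^{-1}\Gamma\|^2\|BfB\|_{HS}\le\tfrac12\|A'\|_{HS}.
$$
Since $f=\Pi_Lf$, the covariance of $\operatorname{Tr}A\Xi$ with $\langle\xi''_L,f\rangle$ equals $\operatorname{Tr}A'J^TfJ$, which is at least $\frac12\|A'\|_{HS}^2$. By the Schwarz inequality,
$$
\operatorname{Var}(\operatorname{Tr}A\Xi)\ge\frac{\|A'\|_{HS}^4}{4\|f\|_2^2}\ge\frac{\|A'\|_{HS}^2}{16}\ge\frac{\|A\|_{HS}^2}{32}=\frac N{64}\operatorname{Var}(\operatorname{Tr}AW).
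$$
Hence $\Xi=\Xi_0+\sqrt{N/64}\,W$ on an extended space, with $W$ independent of $(\xi',\Xi_0)$. Define $M$ by
$$\frac{Z+\kappa_L}{\sigma\sqrt N}=M+\sqrt{t/64}\,W .$$
On the exceptional event for $\xi'$, take $M=0$ and an independent $W$. Then $M$ is independent of $W$, we have $\|M\|\prec1$, and part 2 follows from (5.3). ∎

## 6 Proof of Theorem 2.4

The bound on $\mu_a$ follows from Proposition 3.2(1). Let $\theta_\eta(y)=\eta/(\pi(y^2+\eta^2))$. For probability measures $\nu,\nu'$ and a probability density $\rho$,
$$
\|\theta_\eta*(\nu-\nu')\|_1\le\frac{W_1(\nu,\nu')}\eta,\qquad\|\theta_\eta*\rho-\rho\|_1\le C\big(\eta\,\mathrm{TV}(\rho)\big)^{1/2}. \tag{6.1}
$$
The second bound follows by integrating $\|\rho(\cdot-y)-\rho\|_1\le\min(2,|y|\mathrm{TV}(\rho))$ against $\theta_\eta$.

Take $\eta_0=N^{-1/30}$ and integrate Proposition 3.1 over $x$ and over $E\in[-3,3]$. The measure $\theta_{\eta_0}*\rho_{sc}$ has mass $O(\eta_0)$ outside this interval, and both measures being compared have total mass one. Together with Proposition 3.2(1) and (6.1), this yields
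$$\|\theta_{\eta_0}*(\nu_\ell-\rho_{sc})\|_1\prec N^{-1/60}. \tag{6.2}$$

Apply Proposition 3.2(2) with $t_1=N^{-1/40}$ and with $t_2=N^{-51/100}$, on a common extension of the probability space. We obtain matrices $M_i$ and densities $\rho_i=\rho_{M_i,t_i/64}$. Summing the rigidity bound of Lemma 3.3 over $a$, and using that all supports have size $O_\prec(1)$, we find
$$W_1(\nu_\ell,\rho_i)\prec t_iN^{-1/2}+N^{-1},\qquad\mathrm{TV}(\rho_i)\prec t_i^{-1}. \tag{6.3}$$
By (6.1)–(6.3) at the scale $\eta_0$,
$$\|\rho_1-\rho_{sc}\|_1\prec N^{-1/60}+(\eta_0/t_1)^{1/2}\prec N^{-1/240}.$$
At the scale $\eta_1=N^{-52/100}$, we get in the same way
$$\|\rho_2-\rho_1\|_1\prec t_1N^{-1/2}\eta_1^{-1}+(\eta_1/t_2)^{1/2}\prec N^{-1/200}.$$
Therefore
$$\|\rho_2-\rho_{sc}\|_1\prec N^{-1/240},\qquad W_1(\nu_\ell,\rho_2)\prec N^{-1}. \tag{6.4}$$
Since $\operatorname{Im}m_\ell(\cdot+\mathrm i\eta)=\pi\,\theta_\eta*\nu_\ell$, the theorem follows from (6.1) and (6.4). ∎

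## 7 Proof of GOE limit

*Proof of Theorem 2.5.* Let $O$ be bounded and Lipschitz. By Theorem 2.4, with high probability $\mathcal N(\lambda_{\ell^2+a}(H))=\ell^2+NF_{sc}(\mu_a)$ for all $1\le a\le N$. By Proposition 3.2(2), the spacings $s_{\ell^2+a}$ with $a<N$ differ by $O_\prec(N^{-1/100})$ from the spacings $\hat s_a$ of $M_2+\sqrt{t_2/64}\,W$.

By (6.4), $M_2$ satisfies the hypotheses of Proposition 3.4 with high probability. We apply that proposition conditionally on $M_2$. For every $\delta>0$, the average of $O$ over the $\ell$-th cluster is then within $2\delta$ of $\langle O\rangle$ with high probability.

The Borel–Cantelli lemma, applied to a countable convergence-determining family of $O$, proves the statement for single clusters. The first $n$ indices consist of complete clusters and $O(\sqrt n)$ further indices, so the statement for the whole spectrum follows. ∎

It remains to prove Proposition 3.4. From now on, $\lambda_a=\lambda_a(M+\sqrt\tau W)$ and $\rho=\rho_{M,\tau}$. Fix $0<\delta<1/2$, and set
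$$K=\lfloor N^{1/100}\rfloor,\qquad K'=K^4,\qquad R=(\log N)^5 .$$
The ordered eigenvalues have density proportional to
$$
\prod_{a<b}(\lambda_b-\lambda_a)\exp\Big(\phi(\lambda)-\frac N{4\tau}\sum_a\lambda_a^2\Big),\qquad
\phi(\lambda)=\log\int_{O(N)}e^{\frac N{2\tau}\operatorname{Tr}MU\operatorname{diag}(\lambda)U^T}dU. \tag{7.1}
$$
The function $\phi$ is symmetric and convex, and $|\partial_a\phi|\le N\|M\|/(2\tau)$. By symmetry and convexity, $\partial_a\phi(\lambda)$ is nondecreasing in $a$.

### 7.1 Good blocks

We divide the indices into blocks $\{k,\dots,k+K\}$ with $k\in K\mathbb N$. A block is *regular* if the following deterministic conditions hold.

- (a) We have $2K'<k<N-2K'$, and the oscillation of $\rho$ on $[\gamma_{k-2K'},\gamma_{k+2K'}]$ is at most $K^{-5}$.
- (b) Some $E\in[\gamma_k,\gamma_{k+K}]$ satisfies $\rho(E)\ge\delta$ and $|\rho_{sc}(E)-\rho(E)|\le\delta\rho(E)$.

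For such an $E$, put $\varrho_k=\rho(E)\in[\delta,1]$. Define
$$\Delta_k=\frac{\lambda_{k+K}-\lambda_k}K,\qquad x_b=\frac{\lambda_{k+b}-\lambda_k}{\Delta_k},$$
so that $x_0=0$ and $x_K=K$. A regular block is *good* if

- (G1) $|N\varrho_k\Delta_k-1|\le R/K$, and $|x_b-b|\le R\max(1,|b|/K)$ for $-K'\le b\le K+K'$;
- (G2) $\sum_{b\notin[-K',K+K']}x_b^{-2}\le K^{-3}$;
- (G3) $K^2\Delta_k\big(\partial_{k+K-1}\phi(\lambda)-\partial_{k+1}\phi(\lambda)\big)\le1$.

**Lemma 7.1.** With high probability, all but a fraction $5\delta$ of the blocks are good.

*Proof.* Each point lies in $O(K^3)$ of the intervals in (a). So (a) fails for a fraction $O(K^9(1+\mathrm{TV}(\rho))/N)=o(1)$ of the blocks. The points $E$ that violate the inequalities in (b) have $\rho$-measure at most $4\delta+\|\rho-\rho_{sc}\|_1/\delta$. So (b) fails for a fraction at most $4\delta+o(1)$.

For a regular block, $N\varrho_k(\gamma_{k+b}-\gamma_k)=b+o(1)$ for $|b|\le2K'$. Lemma 3.3(2) then gives (G1) for all regular blocks with high probability. In particular, $1/(2N)\le\Delta_k\le2/(\delta N)$.

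Let $\nu$ be the empirical measure of the $\lambda_a$. If (G1) holds and (G2) fails, then on $[\lambda_k,\lambda_{k+K}]$,
$$\theta_{K'\Delta_k}*\nu\ge c\delta K'\sum_{b\notin[-K',K+K']}x_b^{-2}\ge c\delta K .$$
By the weak type maximal inequality, the set where $\sup_\eta\theta_\eta*\nu\ge c\delta K$ has length at most $C/(\delta K)$. Each of these blocks has length at least $K/(2N)$, so they form a fraction $O(1/(\delta K))$.

Finally, by monotonicity, the differences $\partial_{k+K-1}\phi-\partial_{k+1}\phi$ sum to at most $N\|M\|/\tau$. Thus (G3) fails for a fraction $O(K^3\|M\|/(\delta N\tau))=o(1)$. ∎

### 7.2 A reference measure

Let $\mathcal B=\{-K',\dots,-1\}\cup\{K+1,\dots,K+K'\}$. For $0=x_0<x_1<\dots<x_K=K$, put
$$
\varpi(x)=\prod_{0\le a<b\le K}(x_b-x_a)\prod_{a=1}^{K-1}e^{u(x_a)},\qquad u(y)=\sum_{b\in\mathcal B}\log|y-b| .
$$
Let $\mathbb Q$ be the probability measure with density proportional to $\varpi$ on the convex set $\Omega=\{x:\max_a|x_a-a|\le R\}$. It does not depend on $M$ or $\tau$. Write $D(y)=\min(y,K-y)$. On $(0,K)$, the function $u$ is concave, with $|u'|\le C\log K$ and $|u''|\le C/D$. We also define
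$$
\Phi(x)=\frac1K\sum_{a=0}^{K-r}O(x_{a+1}-x_a,\dots,x_{a+r}-x_{a+r-1}),\qquad\bar\Phi=\int\Phi\,d\mathbb Q .
$$
Finally, let $\vartheta=20R/K^2$ and $\mathsf t_\pm(y)=y\pm\vartheta y(K-y)$. These are increasing diffeomorphisms of $[0,K]$, and they act on $x$ coordinatewise.

**Lemma 7.2.**

1. $\mathbb Q(|\Phi-\bar\Phi|>\delta)\le2\exp(-c\delta^2K/R^2)$.
2. The set $\Omega'=\{x\in\Omega:D(x_a)\ge K^{-3}\text{ for }0<a<K\}$ satisfies $\mathbb Q(\Omega')\ge1/2$.
3. For $x\in\Omega$, we have $|\mathsf t_\pm x_a-a|\le6R$, $\ \pm\sum_a(\mathsf t_\pm x_a-a)\ge KR$, and
$$\varpi(\mathsf t_\pm x)\prod_{a=1}^{K-1}\mathsf t_\pm'(x_a)\ge e^{-CR^2\log K}\varpi(x).$$

*Proof.* (1) Use the gaps $g_a=x_a-x_{a-1}$ as coordinates on the hyperplane $\sum g_a=K$. Then $-\log\varpi$ is the sum of $-\sum_a\log g_a$ and a convex function. Since $g_a\le3R$ on $\Omega$, its Hessian is at least $(3R)^{-2}$. The function $\Phi$ is $CK^{-1/2}$-Lipschitz in $g$. The claim is the concentration inequality for uniformly log-concave measures.

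(2) The map $x_a\mapsto(1-K^{-3})x_a+K^{-3}a$ sends $\Omega$ into $\Omega'$ and has Jacobian $1-o(1)$. It multiplies each factor $x_b-x_a$ by at least $1-K^{-3}$, and it changes $\sum_au(x_a)$ by $o(1)$.

(3) The first two bounds follow from $y(K-y)\le K^2/4$ and $\sum_ax_a(K-x_a)\ge K^3/7$. The logarithm of the Jacobian is $O(R)$. The logarithm of the Vandermonde product changes by
$$\sum_{a<b}\log\big(1\pm\vartheta(K-x_a-x_b)\big)=O(\vartheta K^2R+\vartheta^2K^4)=O(R^2),$$
since $\sum_{a<b}(K-a-b)=0$. Next, $u(\mathsf t_\pm y)-u(y)=\pm\vartheta\chi(y)+O(R^2/K)$, where $\chi(y)=y(K-y)u'(y)$. The function $\chi$ is odd about $K/2$, so $\sum_a\chi(a)=0$. Since $|\chi'|\le CK\log K$, we get $\vartheta\sum_a\chi(x_a)=O(R^2\log K)$. ∎

### 7.3 Comparison with the reference measure

**Lemma 7.3.** For each regular block, the probability that it is good and that $|\Phi(x)-\bar\Phi|>\delta$ is at most $e^{-\sqrt K}$ for large $N$.

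*Proof.* Condition on all $\lambda_b$ with $b\le k$ or $b\ge k+K$. We may assume (G2) and the part of (G1) that involves only these eigenvalues. Below, $a$ ranges over $1,\dots,K-1$.

*Step 1: the conditional density.* Let $\bar\lambda$ be obtained from $\lambda$ by replacing the $K-1$ free coordinates by their mean. Symmetry and convexity give
$$0\le\phi(\lambda)-\phi(\bar\lambda)\le\nabla\phi(\lambda)\cdot(\lambda-\bar\lambda).$$
The right side is at most $1$ under (G3). Moreover, $\phi(\bar\lambda)$ is a convex function of $\sum_ax_a$.

The quadratic term in (7.1) is affine in $\sum_ax_a$ up to an error $O(N\Delta_k^2K^3/\tau)=o(1)$. By (G2) and Taylor expansion, the logarithmic interaction with the points $x_b$, $b\notin[-K',K+K']$, is affine in $\sum_ax_a$ up to $O(1)$. Thus the conditional density of $x$ is proportional to
$$
\varpi(x)\exp\Big(\sum_a\big(h(x_a)-h(a)\big)+f\Big(\sum_a(x_a-a)\Big)+\varepsilon(x)\Big),\qquad h(y)=\sum_{b\in\mathcal B}\log\frac{y-x_b}{y-b}. \tag{7.2}
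$$
Here $f$ is convex, $\varepsilon\ge-C$ everywhere, and $\varepsilon\le C$ under (G3).

*Step 2: the function $h$.* We claim that $|h'(y)|\le CR\log K/D(y)$ on $(0,K)$. The $b$-th term of $h'$ is $(x_b-b)/((y-x_b)(y-b))$. There are $O(R)$ terms with $|y-b|\le4R$, each of modulus at most $2/D(y)$. The other terms with $|b|\le2K$ are bounded by $4R/|y-b|^2$, and those with $|b|>2K$ by $CR/(K|b|)$. Summing proves the claim.

Since $1/(y-x_b)>0$ for $b<0$, we also have $h'\ge-C\log K$ on $(0,1]$. Hence $h(y)\le h(1)+C\log K$ there, and the corresponding bound holds near $K$.

Suppose that $|x_a-a|\le6R$ for all $a$. An index with $D(a)\ge12R$ has $|h(x_a)-h(a)|\le CR^2\log K/D(a)$. Each of the $O(R)$ other indices has $h(x_a)-h(a)\le CR\log^2K$, and the same bound holds in modulus if $D(x_a)\ge K^{-4}$. So the first sum in (7.2) is at most $CR^2\log^2K$ on $\Omega$, and at least $-CR^2\log^2K$ on $\mathsf t_\pm\Omega'$.

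*Step 3: the convex term.* Choose the sign so that $f(\pm KR)\ge f(\mp KR)$. By convexity and Lemma 7.2(3), the term $f$ in (7.2) is at most $f(\pm KR)$ on $\Omega$ and at least $f(\pm KR)$ on $\mathsf t_\pm\Omega'$.

We bound the normalizing constant of (7.2) from below by the integral over $\mathsf t_\pm\Omega'$. A good block has $x\in\Omega$. By Lemma 7.2, the conditional probability in question is therefore at most
$$
e^{CR^2\log^2K}\,\frac{\mathbb Q(|\Phi-\bar\Phi|>\delta)}{\mathbb Q(\Omega')}\le4\exp\big(CR^2\log^2K-c\delta^2K/R^2\big)\le e^{-\sqrt K}.\qquad∎
$$

*Proof of Proposition 3.4.* In a good block, (b) and (G1) give $\hat s_{k+a}=(1+O(\delta))(x_{a+1}-x_a)$ for $0\le a<K$. The gaps $x_{a+1}-x_a$ sum to $K$ and $O$ is Lipschitz, so the average of $O$ over the block is $\Phi(x)+O(\delta)$. By Lemmas 7.1 and 7.3, with high probability,
$$|\mathcal A_O(M+\sqrt\tau W)-\bar\Phi|\le C\delta,$$
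where $C$ depends only on $O$. This applies in particular to $M=0$ and $\tau=1$. Taking expectations in that case gives $|\bar\Phi-\langle O\rangle|\le C\delta+o(1)$. Since $\delta$ is arbitrary, the proof is complete. ∎

## Appendix A. Properties of the free convolution

*Proof of Lemma 3.3.* Let $\nu_M$ be the empirical spectral measure of $M$, and set
$$v(u)=\inf\Big\{v\ge0:\int\frac{\tau\,\nu_M(dy)}{(u-y)^2+v^2}\le1\Big\}.$$
Biane [3] proved that $v$ is continuous and that $\rho(\Psi(u))=v(u)/(\pi\tau)$ for an increasing homeomorphism $\Psi$ of $\mathbb R$. The function $v$ vanishes for $|u|\ge\|M\|+1$. It is analytic on each component $I$ of $\{v>0\}$.

The function $(u,p)\mapsto\int(y^2-2uy+p)^{-1}\nu_M(dy)$ is convex on $\{p>u^2\}$ and decreasing in $p$. Its level curve $p=u^2+v(u)^2$ is therefore convex over $I$, that is, $1+v'^2+vv''\ge0$. With $\varsigma=(1+v'^2)^{1/2}$, this gives
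$$
\Big(\frac{vv'}\varsigma\Big)'=\frac{v'^2}\varsigma+\frac{vv''}{\varsigma^3}\ge\varsigma-\frac2\varsigma\ge|v'|-2 .
$$
Since $vv'/\varsigma$ tends to zero at both ends of $I$, we get $\int_I|v'|\le2|I|$. Summing over $I$ proves part 1.

For part 2, we use [11, Corollary 3.2] with $\beta=1$ and zero potential. It states that, for bounded initial data and times at most $(\log N)^{-2}$, the $a$-th particle of Dyson Brownian motion lies with high probability between the quantiles of index $a\pm C(\log N)^{3+\epsilon}$ of the free convolution, up to an error $N^{-D}$. Here $D$ is arbitrary and no regularity of the initial data is assumed. We apply it to $M/N$ at time $\tau/N^2$ and rescale. ∎

## Appendix B. Construction of the operator

**Lemma B.1.** Let $\xi_L$ have independent, centered, uniformly sub-Gaussian coefficients. Let $B=(|-\Delta-E_\ell|+y)^{-1/2}$, where $\ell\ge0$ and $2\ell+1\le y\le L$. Then $\|B\xi_LB\|\prec y^{-1/2}$.

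*Proof.* Put $B'=B\Pi_{L^3}$. We have $\|B-B'\|\le CL^{-3}$, and $\|\xi_L\|_\infty\le L^3$ with high probability. So it suffices to treat $B'$. Write $B'Y_\beta=b_\beta Y_\beta$. Bessel's inequality and the addition theorem give
$$
\sum_\alpha\|B'Y_\alpha f\|_2^2\le\sum_\beta b_\beta^2\|Y_\beta f\|_2^2=\|f\|_2^2\operatorname{Tr}B'^2\le C\|f\|_2^2\log L .
$$
Hence $\|\sum_\alpha(B'Y_\alpha B')^2\|\le Cy^{-1}\log L$. These matrices have dimension $O(L^6)$. By symmetrization and the noncommutative Khintchine inequality, for every fixed even $p$,
$$(\mathbb E\|B'\xi_LB'\|^p)^{1/p}\le C_pL^{6/p}y^{-1/2}\log L .$$
Markov's inequality finishes the proof. ∎

*Proof of Proposition 2.3.* Put $y=L^{1/12}$, $n=\lfloor y^3\rfloor$, $G_0=(-\Delta+y)^{-1}$ and $V_L=\sigma\xi_L$. Lemma B.1 with $\ell=0$ and a Neumann series give, in operator norm and for $L'\in\{L,2L\}$,
$$
(H_{L'}+y)^{-1}=G_0+G_0\Pi_n\big(-V_{L'}+V_{L'}G_0V_{L'}-\kappa_{L'}\big)\Pi_nG_0+O_\prec(y^{-5/2}).
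$$
Inserting the projections $\Pi_n$ costs $O_\prec(1/n)$, because $\|(I-\Pi_n)G_0^{1/2}\|\le1/n$.

We compare the two brackets entrywise. Let $f,f'$ be basis functions of degree at most $n$. Multiplication by either has norm at most $\sqrt{2n+1}$ and changes degrees by at most $n$. In particular, $\langle f,(V_{2L}-V_L)f'\rangle=0$.

The difference of the quadratic terms is $\sigma^2$ times the quadratic form in $(\omega_\alpha)$ with matrix
$$A=\Pi_{2L}fG_0f'\Pi_{2L}-\Pi_LfG_0f'\Pi_L .$$
This matrix has rank $O(L^2)$ and norm $O(n/L^2)$. By the Hanson–Wright inequality, the form equals $\operatorname{Tr}A+O_\prec(n/L)$. For $L<j\le2L$, we have $G_0=(E_j+1)^{-1}+O(n/L^3)$ on the range of $f'P_j$, and $\|fP_j\|_{HS}^2=\|f'P_j\|_{HS}^2=2j+1$. Therefore
$$\sigma^2\operatorname{Tr}A=(\kappa_{2L}-\kappa_L)\langle f,f'\rangle+O(n/L).$$
So the two projected brackets differ by $O_\prec(n^3/L)$ in norm, and
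$$\|(H_{2L}+y)^{-1}-(H_L+y)^{-1}\|\prec y^{-5/2}. \tag{B.1}$$

With high probability, $0<H_{L'}+y\le2(-\Delta+y)$, so $0<\lambda_i(H_{L'})+y\le6y$ for $i\le y$. Weyl's inequality and (B.1) give
$$\max_{i\le y}|\lambda_i(H_{2L})-\lambda_i(H_L)|\prec y^{-1/2}. \tag{B.2}$$

By the resolvent identity, passing from the spectral parameter $-y$ to $\pm\mathrm iv$ multiplies (B.1) by at most $(1+y/v)^2$. By the Borel–Cantelli lemma, the compact operators $(H_L\mp\mathrm iv)^{-1}$ almost surely converge in norm. The limits $G_\infty(\pm\mathrm iv)$ are adjoint to each other and satisfy the resolvent identity. Along $v=L^{1/12}$, the same bounds and Lemma B.1 give
$$\|G_\infty(\mathrm iv)-(-\Delta-\mathrm iv)^{-1}\|=o(1/v).$$
Hence the common kernel of these limits is trivial, and they are the resolvents of a self-adjoint operator $H$. Summing (B.2) over powers of two shows that $H$ is bounded below and gives the stated rate. ∎
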